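\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introTheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{para}[theorem]{}

\newcommand{\weight}{\mathbin{\vrule height 1.6ex depth 0pt width 0.14ex\vrule height 0.14ex depth 0pt width 1.3ex}}
\newcommand{\R}{\mathbf R}
\newcommand{\B}{\mathbf B}
\newcommand{\UU}{\mathbf U}
\newcommand{\F}{\mathbf F}
\newcommand{\HH}{\mathscr H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Int}{Int}

\title{Partial regularity of the Brakke flow\\ from an arbitrary closed hypersurface}
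\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every smooth closed embedded hypersurface in $\R^{k+1}$ is shown to generate a canonical unit density Brakke flow which is smooth outside a closed set of parabolic Hausdorff dimension at most $k$. The singular set therefore has codimension at least two in the space-time track. The dimension $k$ is arbitrary, and no convexity, genericity or non-fattening assumption is made.

On the way we show that any integral Brakke flow, in any codimension, has a unique static tangent flow outside a set of parabolic dimension at most $k$.
\end{abstract}

\begin{tabular}{l p{9cm}}
\textbf{MSC 2020} & 53E10, 49Q20, 35B65\\
\textbf{Keywords} & Brakke flow, level set flow, partial regularity, tangent flows
\end{tabular}

\bigskip

Consider a $k$-dimensional integral Brakke flow $\{\mu(t):t\in J\}$ in an open set $U\subset\R^n$, with space-time measure $\|V\|$ given by $d\|V\|=d\mu(t)\,dt$. The support of $\|V\|$ has parabolic dimension $k+2$. Liu and Workman \cite{LW} recently showed that at $\|V\|$ almost every point the tangent flow is unique, and is a static plane with integer multiplicity. Brakke's theorem gives smoothness near such a point only if the multiplicity is one, and the central question of the regularity theory is how large the singular set can be. We show that every closed hypersurface has an evolution whose singular set has codimension at least two. Below, $\dim_\rho$ denotes parabolic Hausdorff dimension, and $Z(t)=\{x:(t,x)\in Z\}$.

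\begin{introTheorem}\label{A}
Suppose $K_0\subset\R^{k+1}$ is a compact domain with smooth boundary. Then there is a compact set $K\subset[0,\infty)\times\R^{k+1}$ with $K(0)=K_0$, whose relative boundary $M$ has the following properties.
\begin{enumerate}[label=\ref{A}.\arabic*]
\item\label{A1} There is an integral Brakke flow with $\spt\|V\|=M$, such that $\mu(t)=\HH^k\weight M(t)$ for $t=0$ and for almost all $t>0$.
\item\label{A2} There is a closed set $\Sigma\subset M$ with
\[\dim_\rho\Sigma\le k,\]
such that near each point of $M\setminus\Sigma$, $M$ is a smooth embedded mean curvature flow with $K$ on one side. For almost all $t$ the set $\Sigma(t)$ has Hausdorff dimension at most $k-2$, and is empty if $k=1$.
\item\label{A3} $M$ lies in the level set flow of $\partial K_0$, and agrees with the classical flow until the first singular time. The map $K_0\mapsto K$ preserves inclusions, and commutes with isometries and dilations.
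\end{enumerate}
\end{introTheorem}

We compare this with earlier results. Brakke \cite{Brakke} proved almost everywhere regularity under the hypothesis of unit density; see also \cite{KT,Tonegawa}. Ilmanen \cite{Ilmanen} verified that hypothesis when the level set flow does not fatten. Dimension bounds have required more structure. White \cite{White00} obtained the optimal bound $k-1$ for mean convex flows, and Bamler and Kleiner \cite{BK} obtained it for surfaces in $\R^3$. See \cite{CCMS} for generic initial data. For $k\ge3$ and general $K_0$ we know of no earlier bound below $k+2$, even without fattening.

In the non-fattening case $K$ can be read off from the level set function. Ilmanen's theorem then improves from a null set to a set of codimension two.

\begin{introTheorem}\label{B}
Let $K_0$ be as above, and let $u$ be the viscosity solution of the level set equation whose initial value is the signed distance to $\partial K_0$, negative inside $K_0$. If $\{u=0\}$ has empty interior, then $K$ is the closure of $\{u<0\}$. In particular, the boundary of this closure is a smooth mean curvature flow outside a closed set of parabolic dimension at most $k$.
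\end{introTheorem}

An arbitrary Brakke flow need not satisfy \ref{A2}. Two static crossing hyperplanes have a singular set of parabolic dimension $k+1$, and this is the optimal bound for static flows by the recent preprint \cite{OAI2}. What does hold for every flow is the following sharpening of the almost everywhere uniqueness theorem of \cite{LW}. By a \emph{book} we mean a non-zero stationary varifold which is a finite sum of $k$-dimensional half-planes with a common boundary through the origin. A plane with integer multiplicity is a book.

\begin{introTheorem}\label{C}
Suppose $\{\mu(t):t\in J\}$ is a $k$-dimensional integral Brakke flow over $J\times U$, with $J$ open, in any codimension. Then at each point of $\spt\|V\|$, outside a set of parabolic dimension at most $k$, the tangent flow is unique and is a static book.
\end{introTheorem}

A plane which suddenly vanishes shows that the bound in \textbf{Theorem \ref{C}} is attained. In \textbf{Theorem \ref{A}} the expected optimal bound is $k-1$, and we do not reach it. In particular, we do not rule out sheets merging on a set of positive $\HH^k$ measure at one instant, such as the first singular time.

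The idea behind \textbf{Theorem \ref{A}} is to select a flow that cannot remain at an unstable static singularity. The level set flow of $K_0$ is the largest weak set flow starting from $K_0$. Maximality forces it to fill thin cracks and to open up crossings. It may, however, retain thin films, whose boundaries look like planes of multiplicity two. We define $K$ as the largest weak set flow in which films of vanishing relative thickness are deleted. The rule for deletion passes to unions, so a largest such flow exists, and it keeps the maximality needed for cracks and crossings.

We then show that $K$ is a limit of level set flows from which small balls have been removed. This puts an integral Brakke flow on $M$, and by \textbf{Theorem \ref{C}} we need only consider points whose unique tangent flow is a static book. The deletion rule and an explicit barrier show that this book is a plane with $K$ on one side. Its multiplicity may exceed one. By adding a tiny cap to $K$, we prove that $M$ is nevertheless smooth in a paraboloid to the future of the point. Singular points with this property form a set of dimension at most $k$.

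For \textbf{Theorem \ref{C}} we use integrality. Where points of equal density spread over $k-1$ spatial directions, the density ratio is a half-integer up to an error controlled by its own decrease. This gives power decay outside a set of dimension $k$.

Several ingredients have a history. Lemma \ref{outer} adapts the construction of the outer Brakke flow by Hershkovits and White \cite{HW20}. That holes in a nearly flat flow expand goes back to Brakke \cite{Brakke} and White \cite{White00}. Instability of singular minimal surfaces under Brakke flow is studied in \cite{ST,Motegi}, and the way outermost flows leave isolated conical singularities in \cite{CDS}. Obtaining decay from an abundance of points of equal density is an idea of Simon \cite{Simon}, and the counting of scales follows \cite{CHN}. The weak type argument in Lemma \ref{integer} also appears in \cite[Section 2]{OAI1}. No result of \cite{OAI1,OAI2} is used.

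Section \ref{sec:pre} contains notation and the known results that we rely on. \textbf{Theorem \ref{C}} is proved in section \ref{sec:unique}. The set $K$ and the Brakke flows on its boundary are constructed in section \ref{sec:flow}. Section \ref{sec:reg} contains the proofs of \textbf{Theorem \ref{A}} and \textbf{Theorem \ref{B}}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation}

\begin{para}[Space-time]
Open and closed Euclidean balls are written $\UU(x,r)$ and $\B(x,r)$. On points $X=(t,x)$ of $\R\times\R^n$ we use the metric
\[\rho((t,x),(s,y))=\max\{|t-s|^{1/2},|x-y|\},\]
with closed balls $\B_\rho(X,r)$. The symbols $\nabla$ and $D$ refer to the space variables. We put $Z^{X;r}=\{(s,y):(t+r^2s,x+ry)\in Z\}$. Convergence of closed sets means local Hausdorff convergence. Boundaries of subsets of $[a,\infty)\times\R^n$ are taken relative to that half-space.
\end{para}

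\begin{para}[Varifolds]
We follow \cite{Allard}. A subspace $S$ is identified with the orthogonal projection onto it, and $S^\perp=1-S$. The weight and first variation of a varifold $W$ are $\|W\|$ and $\delta W$.
\end{para}

\subsection{Brakke Flow}

\begin{definition}
A family of Radon measures $\{\mu(t):t\in J\}$ over $U$ is a \emph{Brakke flow} if
\[
\mu(t_2)(\phi)-\mu(t_1)(\phi)\le\int_{t_1}^{t_2}\mathscr B(\mu(t),\phi)\,dt
\]
for all $t_1<t_2$ in $J$ and all non-negative $\phi\in C^2_c(U)$. Here $\mathscr B(\mu,\phi)=\int-\phi|\mathbf h|^2+\nabla\phi\cdot\mathbf h\,d\mu$ if, in $\{\phi>0\}$, $\mu$ is the weight of an integral $k$-varifold with first variation $-\mathbf h\mu$ and $\int\phi|\mathbf h|^2d\mu<\infty$. Otherwise $\mathscr B(\mu,\phi)=-\infty$.
\end{definition}

All Brakke flows in this paper are thus integral. See \cite{Lahiri} for the equivalence with the other usual definitions. For almost all $t$, $\mu(t)$ is the weight of an integral varifold $V(t)$. As in \cite{LW}, $V$ is the measure $dV(t)\,dt$, and $V^{X;r}$ is the corresponding measure of the flow $s\mapsto r^{-k}\mu(t+r^2s)(x+r\,\cdot)$. Limits of $V^{X;r}$ along sequences $r\downarrow0$ are the tangent flows at $X$.

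\begin{para}[Dissipation]\label{diss}
By Brakke's inequality for time dependent test functions,
\[\textstyle\mathscr E(\psi)=\int\partial_t\psi+\mathbf h\cdot\nabla\psi\,d\|V\|\]
defines a Radon measure over $(\Int J)\times U$, and $\mathscr E\ge|\mathbf h|^2\|V\|$.
\end{para}

\begin{para}[Monotonicity and its consequences, see \cite{Brakke,Ilmanen,White97,LW}]\label{mono}
If $U=\R^n$ and the masses are finite, then
\[\textstyle t\mapsto\int(T-t)^{-k/2}\exp\bigl(-\frac{|y-x|^2}{4(T-t)}\bigr)\,d\mu(t)_y\]
is non-increasing for $t<T$. For any flow, $r^{-k-2}\|V\|(\B_\rho(X,r))$ is locally uniformly bounded above, and is at least $c(n)>0$ when $X\in\spt\|V\|$. If $\mu(t)$ vanishes on $\UU(x,r)\subset U$, then $\mu(t+s)$ vanishes on $\UU(x,(r^2-2ks)^{1/2})$.
\end{para}

\begin{para}[Compactness, {\cite[7.1]{Ilmanen}}]\label{compact}
A sequence of Brakke flows with locally bounded masses has a subsequence which converges at every time to a Brakke flow. The space-time measures converge, and by \ref{mono} so do their supports in $(\Int J)\times U$.

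The assertions about measures remain true if the flows jump upwards at finitely many times, provided that the total mass added in each bounded time interval tends to zero. Indeed, after subtracting the accumulated jumps and a linear function, $t\mapsto\mu_j(t)(\phi)$ is locally non-increasing. Helly's theorem then gives convergence at every time. Brakke's inequality holds with an error tending to zero. It passes to the limit by Fatou's lemma and the upper semicontinuity of $\mathscr B(\cdot,\phi)$, see \cite[Section 7]{Ilmanen}.
\end{para}

\begin{para}[Constancy]\label{constancy}
Suppose that, in some open set, a Brakke flow is supported in a smooth embedded mean curvature flow with connected slices $N(t)$. Then $\mu(t)=\theta(t)\HH^k\weight N(t)$ for almost all $t$, with $\theta$ integer valued and non-increasing. Indeed, for almost all $t$, tangential variations show that the multiplicity lies in $W^{1,1}_{\rm loc}(N(t))$. Being integer valued, it is constant. Brakke's inequality then reads $\theta'\le0$.
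\end{para}

\begin{para}[Local regularity, \cite{Brakke,KT,Tonegawa}]\label{brakke}
Suppose Brakke flows converge to a static plane of multiplicity one in an open subset of space-time. Then, on compact subsets, their supports are eventually smooth graphical mean curvature flows over that plane.
\end{para}

\begin{para}[Stratification, \cite{White97}]\label{strat}
A book has weight $\sum_i\theta_i\HH^k\weight(L+[0,\infty)e_i)$. Here $L$ is a $(k-1)$-dimensional subspace, the $e_i\in L^\perp$ are distinct unit vectors, the $\theta_i$ are positive integers, and $\sum_i\theta_ie_i=0$. Its density at the origin is $\frac12\sum_i\theta_i\in\frac12\mathbf Z$. By White's stratification theorem, every point of $\spt\|V\|$ outside a set of parabolic dimension at most $k$ has at least one tangent flow which is a static book.
\end{para}

\subsection{Weak Set Flows}

Here $n=k+1$. For a smooth function $f$ with $\nabla f\ne0$ we write
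\[\mathbf Nf=\partial_tf-\trace\bigl(D^2f|(\nabla f)^\perp\bigr).\]

\begin{para}\label{wsf}
A closed set $Z\subset[a,\infty)\times\R^n$ is a \emph{weak set flow} (starting at $a$) if every smooth flow of closed hypersurfaces which is disjoint from $Z$ at some time $t\ge a$ stays disjoint from it. We use the following facts, see \cite[Section 10]{Ilmanen} and \cite{HW23}.
\begin{enumerate}[label=\ref{wsf}.\arabic*]
\item\label{test} A closed set $Z$ is a weak set flow if and only if the following holds. Whenever $X=(t,x)\in Z$ with $t>a$, $f$ is smooth near $X$, $\nabla f(X)\ne0$, and the restriction of $f$ to $Z\cap([a,t]\times\R^n)$ has a local minimum at $X$, then $\mathbf Nf(X)\le0$.
\item\label{past} Each point of a weak set flow with $t>a$ is a limit of points of the flow with smaller times. A weak set flow with $Z(a)=\emptyset$ is empty.
\item Closures of unions, limits, and concatenations in time of weak set flows are weak set flows. The initial slice of a limit is the limit of the initial slices.
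\item\label{avoid} The distance between the slices of two compact weak set flows is non-decreasing.
\item For compact $A$ there is a largest weak set flow $\F_a(A)$ with slice $A$ at the starting time $a$. It is compact, and is the level set flow of \cite{CGG,ES}.
\item\label{incl} For a Brakke flow in $\R^n$, the closure of $\bigcup_t\{t\}\times\spt\mu(t)$ is a weak set flow.
\end{enumerate}
By \ref{test} and \ref{past}, a relatively open and closed subset of a weak set flow is empty if its initial slice is empty.
\end{para}

\begin{para}[Enhanced motions, {\cite[8.1 and Section 11]{Ilmanen}}]\label{enhanced}
Let $E$ be a bounded open set with smooth boundary. There are a Brakke flow on $[0,\infty)$ with $\mu(0)=\HH^k\weight\partial E$, and sets $E(t)$ of finite perimeter with $E(0)=E$, such that $t\mapsto\mathbf 1_{E(t)}$ is continuous in $L^1$ and $|D\mathbf 1_{E(t)}|\le\mu(t)$ for all $t$.
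\end{para}

\section{Uniqueness of Tangent Flows}\label{sec:unique}

In this section the codimension is arbitrary. Fix a smooth non-increasing $\varphi\colon[0,\infty)\to[0,\infty)$ with $\varphi'<0$ on $[0,1]$, $\varphi=0$ on $[4,\infty)$, and $\int_{\R^k}\varphi(|x|^2)\,dx=1$.

\begin{lemma}\label{integer}
Let $Q\subset\R^k$ be an open cube, and let $\psi\in C_c^\infty(Q)$ with $\int\psi=1$. Suppose $m\in L^1(Q)$ is integer valued and
\[\textstyle|\int m\Div Y|\le\eps\|Y\|_{C^1}\quad\text{for all }Y\in C_c^\infty(Q,\R^k).\]
Then $\dist(\int m\psi,\mathbf Z)\le C(Q,\psi)\eps$.
\end{lemma}

\begin{proof}
Put $c=\int m\psi$. By successive integration in the coordinate directions, any $\zeta\in C_c^\infty(Q)$ can be written as $\psi\int\zeta+\Div Y$, with $Y\in C_c^\infty(Q,\R^k)$ and $\|Y\|_{C^1}\le C\|\zeta\|_{C^1}$. Hence $|\int(m-c)\zeta|\le C\eps\|\zeta\|_{C^1}$.

Fix $\zeta_0\in C_c^\infty(Q)$ equal to $1$ on a smaller cube $Q'$, and let $v=\zeta_0(m-c)$. For every smooth $Y$,
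\[\textstyle|\int v\Div Y|\le|\int m\Div(\zeta_0Y)|+|\int(m-c)\nabla\zeta_0\cdot Y|\le C\eps\|Y\|_{C^1(\overline Q)}.\]
By the Hahn--Banach theorem, $\partial_iv=\sum_j\partial_jT_{ij}+f_i$ for measures $T_{ij}$ and $f_i$ on $\overline Q$ of total variation at most $C\eps$. Let $\Phi$ be the fundamental solution of the Laplacian. As $v$ has compact support,
\[\textstyle v=\sum_{i,j}\partial_i\partial_j\Phi*T_{ij}+\sum_i\partial_i\Phi*f_i.\]
Convolution with $\partial_i\partial_j\Phi$ is of weak type $(1,1)$, see \cite[Chapter II]{Stein}, and $\partial_i\Phi$ is locally integrable. We apply this to mollifications of $v$ and pass to the limit, obtaining
\[\mathscr L^k(Q\cap\{|v|>\lambda\})\le C\eps/\lambda\quad\text{for }\lambda>0.\]
Since $|v|\ge\dist(c,\mathbf Z)$ on $Q'$, the conclusion follows.
\end{proof}

The point of the next lemma is that its error is linear in $\eps$, and not of order $\eps^{1/2}$.

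\begin{lemma}\label{half}
Suppose $W$ is an integral $k$-varifold in $\UU(0,3)\subset\R^n$, $L$ is a $(k-1)$-dimensional subspace, and
\[\textstyle\|\delta W\|(\UU(0,3))+\int|S^\perp x|^2+|S^\perp L|^2\,dW_{(x,S)}\le\eps.\]
Then $\dist\bigl(\int\varphi(|x|^2)\,d\|W\|,\frac12\mathbf Z\bigr)\le C(n)\eps$.
\end{lemma}

\begin{proof}
Write $x=z+w$ with $z\in L$ and $w\in L^\perp$, and let $\pi(x)=(z,|w|)\in L\times\R=\R^k$. The last coordinate of $\R^k$ is called $s$. We have $\|W\|(L)=0$ and $\int|S^\perp w|^2dW\le C\eps$. For $w\ne0$ let $P=L\oplus\R w$, which $D\pi$ identifies isometrically with $\R^k$, and put $T=PS^\perp P$. The blocks of $T$ satisfy
\begin{equation}\label{blocks}
|T_{zz}|\le|S^\perp L|^2,\qquad|T_{zs}|\le|S^\perp L|\frac{|S^\perp w|}{|w|},\qquad T_{ss}=\frac{|S^\perp w|^2}{|w|^2}.
\end{equation}

Call a smooth field $Y=(a,b)$ on $L\times\R$ \emph{symmetric} if it has compact support in $\UU(0,3)$, $a$ is even in $s$, and $b$ is odd in $s$. Then $g=a\circ\pi+(b\circ\pi)\,w/|w|$ is smooth on $\R^n$. Since $D(w/|w|)=P^\perp/|w|$ and $\trace(SP^\perp)=\trace T$,
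\begin{equation}\label{lift}
\trace(S\,Dg)=\Div Y-\trace(T\,DY)+s^{-1}b\trace T,
\end{equation}
with $Y$ and $s$ evaluated at $\pi(x)$. By parity, $|s^{-1}b-\partial_sb|\le C_Ys^2$ and $|\partial_sa|+|\nabla_zb|\le C_Y|s|$. Hence \eqref{blocks} and \eqref{lift} give
\begin{equation}\label{div}
\textstyle|\int(\Div Y)\circ\pi\,d\|W\||\le C_Y\eps.
\end{equation}

Fix a cube $Q$ with closure in $\UU(0,3)\cap\{s>1\}$, and $\psi$ as in \ref{integer}. Over $Q$ we have $\int\trace T\,dW\le C\eps$. A field supported in $Q$ extends to a symmetric one, so for such fields \eqref{div} holds with $C_Y=C\|Y\|_{C^1}$. The Jacobian of $\pi$ on $S$ is $\det(1_P-T)^{1/2}$, which lies between $1-\trace T$ and $1$. By the area formula, $\pi_\sharp\|W\|$ is therefore within $C\eps$, in total variation on $Q$, of $m\mathscr L^k$ for an integer valued function $m$. Now \ref{integer} shows that $\int\psi\circ\pi\,d\|W\|$ is within $C\eps$ of an integer.

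Finally, $\varphi(|z|^2+s^2)-\frac12(\psi(z,s)+\psi(z,-s))$ is even in $s$ and has integral zero. It is thus the divergence of a fixed symmetric field. By \eqref{div}, $\int\varphi(|x|^2)\,d\|W\|$ is within $C\eps$ of $\frac12\int\psi\circ\pi\,d\|W\|$.
\end{proof}

\begin{para}[A monotone density ratio]\label{ratio}
Fix a Brakke flow, $0<\gamma<1$, $\Lambda<\infty$ and $0<r_*<1$. Let $E$ be a bounded set of points $X$ which have a static book as a tangent flow, satisfy $\B_\rho(X,r_*)\subset J\times U$, and obey
\[\|V\|(\B_\rho(X,r))\le\Lambda r^{k+2},\qquad\mathscr E(\B_\rho(X,r))\le r^{k+2\gamma}\qquad\text{for }r\le r_*.\]
Let $X\in E$, $R\ge1$ and $r\le r_*/R$. By \ref{diss} and the Cauchy--Schwarz inequality, the rescaled flow $V^{X;r}$ satisfies
\begin{equation}\label{almost}
\begin{gathered}
\textstyle\int_{\B_\rho(0,R)}|\mathbf h|\,d\|V^{X;r}\|\le Cr^\gamma,\\
\textstyle|\int\partial_t\psi\,d\|V^{X;r}\||\le Cr^\gamma\sup(|\psi|+|\nabla\psi|)
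\end{gathered}
\end{equation}
for smooth $\psi$ supported in $\B_\rho(0,R)$, where $C=C(n,\Lambda,R)$. Next,
\[\textstyle r\frac d{dr}\|V^{X;r}\|(\psi)=-\int k\psi+x\cdot\nabla\psi+2\partial_t(t\psi)\,d\|V^{X;r}\|.\]
Using \eqref{almost} and the first variation along the field $\psi x$, we obtain
\begin{equation}\label{scale}
\textstyle\bigl|r\frac d{dr}\|V^{X;r}\|(\psi)+\int S^\perp x\cdot\nabla\psi\,dV^{X;r}\bigr|\le C_\psi r^\gamma.
\end{equation}

Fix a smooth $\chi\ge0$ supported in $(-4,4)$, positive on $[-1,1]$, with $\int\chi=1$. Put
\[\textstyle\theta_X(r)=\int\chi(t)\varphi(|x|^2)\,d\|V^{X;r}\|.\]
By \eqref{scale} there is $C_1=C_1(n,\Lambda,\gamma)$ such that $\theta_X(0+)$ exists, and such that $G_X(r)=\theta_X(r)-\theta_X(0+)+C_1r^\gamma$ satisfies
\begin{equation}\label{G}
\textstyle rG_X'(r)\ge r^\gamma+c\int_{\B_\rho(0,1)}|S^\perp x|^2\,dV^{X;r}\qquad\text{for }r\le r_*/2.
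\end{equation}
Thus $G_X$ is positive and increasing, with $G_X(0+)=0$. By \ref{strat}, $\theta_X(0+)\in\frac12\mathbf Z$.

We call $X\in E$ \emph{$\delta$-slow at scale $r$} if
\[r\le r_*/32,\qquad G_X(r)\le\delta,\qquad G_X(16r)\le(1+\delta)G_X(r).\]
\end{para}

\begin{lemma}\label{slow}
For each $0<\lambda<1$ there is $\delta>0$ with the following property. In any ball $\B_\rho(Y,r)$, the points of $E$ which are $\delta$-slow at scale $r$ can be covered by $C(n)\lambda^{-k}$ parabolic balls of radius $\lambda r$.
\end{lemma}

\begin{proof}
It suffices to show that the spatial projections of these points lie within $\lambda r$ of an affine $(k-2)$-plane, or that there are no such points if $k=1$. Suppose not. Then there are slow points $X_1,\dots,X_k$ in the ball such that each $x_i$ has distance at least $\lambda r$ from the affine span of its predecessors. Let $X$ be one of them for which $g=G_X(r)$ is largest. We work with $V^{X;r}$, and use the same names for the rescaled points, one of which is now the origin.

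We have $\B_\rho(0,4)\subset\B_\rho(X_i,8)$. Integrating \eqref{G} for $X_i$ from $8r$ to $16r$ gives
\[\textstyle r^\gamma+\int_{\B_\rho(0,4)}|S^\perp(x-x_i)|^2\,dV^{X;r}\le C\delta g\qquad\text{for }i=1,\dots,k.\]
Let $L$ be the span of the differences of the $x_i$. With constants now depending also on $\lambda$,
\[\textstyle\int_{\B_\rho(0,4)}|S^\perp x|^2+|S^\perp L|^2\,dV^{X;r}\le C\delta g.\]
By \eqref{almost}, the integral of $\varphi(|x|^2)$ over the time slices of $V^{X;r}$ has essential variation at most $Cr^\gamma$ on $(-4,4)$. We may therefore choose a slice $W$ which satisfies the hypotheses of \ref{half} with $\eps=C\delta g$, and for which $\int\varphi(|x|^2)\,d\|W\|$ is within $C\delta g$ of $\theta_X(r)$. Hence $\dist(\theta_X(r),\frac12\mathbf Z)\le C\delta g$.

On the other hand, for small $\delta$ the number $\theta_X(r)-\theta_X(0+)=g-C_1r^\gamma$ lies between $g/2$ and $1/4$. Thus $g/2\le C\delta g$, which is false for small $\delta$.
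\end{proof}

\begin{proof}[Proof of \textbf{Theorem \ref{C}}]
Fix $0<\gamma<1$. Since $\mathscr E$ is a Radon measure, Vitali's covering lemma shows that the points with $\mathscr E(\B_\rho(X,r))>r^{k+2\gamma}$ for arbitrarily small $r$ form a set of dimension at most $k+2\gamma$. By \ref{mono} and \ref{strat}, countably many sets $E$ as in \ref{ratio} cover the rest of $\spt\|V\|$, up to a set of dimension at most $k$. As $\gamma$ is arbitrary, it suffices to prove uniqueness on one such $E$, outside a set of dimension at most $k$.

Suppose first that $X\in E$ and $G_X(r)=O(r^\alpha)$ for some $\alpha>0$. Let $\psi$ be smooth and supported in $\B_\rho(0,R)$. By \eqref{scale}, \eqref{G} and the Cauchy--Schwarz inequality, the variation of $\|V^{X;\,\cdot}\|(\psi)$ on $[r/2,r]$ is at most $C(G_X(Rr)^{1/2}+r^\gamma)$. This is summable over dyadic $r$, so $\|V^{X;r}\|$ converges as $r\downarrow0$. The tangent flow at $X$ is then unique, and it is a static book by the definition of $E$.

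Let $E'$ consist of the other points of $E$. Fix $0<\lambda<1/16$ and $\eta>0$, take $\delta$ from \ref{slow}, and put $r_j=\lambda^j$. For $X\in E'$, monotonicity of $G_X$ gives
\[\liminf_{N\to\infty}N^{-1}\log(1/G_X(r_N))=0.\]
If $j$ is large and $X$ is not $\delta$-slow at scale $r_j$, then $G_X(r_{j-1})>(1+\delta)G_X(r_j)$. Hence, for infinitely many $N$, $X$ belongs to the set $E_N$ of points that are $\delta$-slow at all but at most $\eta N$ of the scales $r_0,\dots,r_{N-1}$.

There are at most $2^N$ possibilities for the set of exceptional scales. For each of them we refine a covering one scale at a time. A ball of radius $r_j$ is replaced by $C\lambda^{-n-2}$ balls of radius $r_{j+1}$ at an exceptional scale, and by $C\lambda^{-k}$ such balls otherwise. Thus $E_N$ is covered by $C_E(2C\lambda^{-k-(n+2)\eta})^N$ balls of radius $r_N$, where $C=C(n)$. It follows that
\[\dim_\rho E'\le k+(n+2)\eta+\frac{\log(2C)}{\log(1/\lambda)}.\]
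We conclude by letting $\eta$ and $\lambda$ tend to $0$.
\end{proof}

\section{The Largest Film-Free Flow}\label{sec:flow}

From now on $n=k+1$.

\begin{definition}\label{thin}
Let $Z\subset[a,\infty)\times\R^n$ be closed, $t\ge a$, and $x,e\in\R^n$. We say $Z$ is \emph{thin along} $(t,x,e)$ if there is a unit vector $v$ perpendicular to $e$ such that
\[\sup\bigl\{|(y-x)\cdot v|:y\in Z(t+s)\cap\B(x+\sqrt s\,e,\sqrt s)\bigr\}=o(\sqrt s)\quad\text{as }s\downarrow0,\]
where $\sup\emptyset=0$. We say $Z$ is \emph{film-free} if, whenever it is thin along $(t,x,e)$,
\[Z(t+s)\cap\UU(x+\sqrt s\,e,\sqrt s/2)=\emptyset\quad\text{for all small }s>0.\]
\end{definition}

Thinness is inherited by closed subsets. The next lemma says that a relatively small hole in a thin flow expands, for a time that is uniform over all subflows.

\begin{lemma}\label{hole}
Suppose a closed set $Y$ is thin along $(t,x,e)$. Then there are $s_0>0$ and $\omega\colon(0,s_0]\to(0,1/2)$, with $\omega(0+)=0$, such that the following holds. If $0<s_1\le s_0$, $Z\subset Y$ is a weak set flow starting at $t+s_1$, and
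\[Z(t+s_1)\cap\UU(x+\sqrt{s_1}\,e,\omega(s_1)\sqrt{s_1})=\emptyset,\]
then $Z(t+s)\cap\UU(x+\sqrt s\,e,\sqrt s/2)=\emptyset$ for $2s_1\le s\le s_0$.
\end{lemma}

\begin{proof}
We may assume that $(t,x)=(0,0)$ and that $v$ is the last coordinate vector. Write $y=(y',y_n)$. Let $d(s)$ be the supremum in \ref{thin}, and put
\[\eps(s)=s+s^{-1/2}\sup_{0<s'\le4s}d(s'),\qquad\omega(s)=6k\eps(s).\]
Choose $s_0$ so that $\eps(s)$ is small, in terms of $k$ and $|e|$, for $s\le s_0$. As $\omega<1/2$, it suffices by iteration to treat $2s_1\le s\le4s_1$. Rescale so that $s_1=1$, and let $\eps$ denote the original $\eps(s_1)$. Then
\[Z(s)\cap\B(\sqrt s\,e,\sqrt s)\subset\{|y_n|\le\eps\}\quad\text{for }1\le s\le4.\]

Choose a smooth function $R$ on $[1,4]$ with $R(1)=4k\eps$, $0\le R'\le2$, and $R=1$ on $[2,4]$. Note that $R(s)\le\frac9{10}\sqrt s$. Let
\[f(s,y)=|y'-\sqrt s\,e|-R(s)-\frac{y_n^2}{2\eps},\qquad H=\{1\le s\le4,\ f\le0,\ |y_n|\le\eps\}.\]
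The set $H$ is compact, $H(s)\subset\UU(\sqrt s\,e,\sqrt s)$, and $H(1)\subset\UU(e,6k\eps)$ is disjoint from $Z(1)$. On $H\cap\{f=0\}$ we have $|y'-\sqrt s\,e|\ge4k\eps$, and so
\[\mathbf Nf=\partial_sf-\frac{k-1}{|y'-\sqrt s\,e|}+\frac1{\eps(1+y_n^2/\eps^2)}\ge-\frac{|e|}2-2+\frac1{4\eps}>0.\]
Suppose $Z$ meets $H$, and take a common point with least time. Near it $Z$ lies in the slab, so $f>0$ on $Z$ at earlier times. By \ref{past}, $f$ vanishes at this point and has a local minimum there in the sense of \ref{test}. This is a contradiction. Thus $Z\cap H=\emptyset$, which gives the conclusion for $2\le s\le4$.
\end{proof}

\begin{definition}\label{K}
Let $K_0\subset\R^n$ be compact. We let $K$ be the closure of the union of all film-free weak set flows $Z$ starting at $0$ with $Z(0)\subset K_0$. We write $M=\partial K$ and $K_{\ge a}=K\cap\{t\ge a\}$.
\end{definition}

\begin{proposition}\label{maximal}
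$K$ is a compact film-free weak set flow with $K(0)=K_0$. For each $a\ge0$, $K_{\ge a}$ contains every film-free weak set flow $Z$ starting at $a$ with $Z(a)\subset K(a)$.
\end{proposition}

\begin{proof}
By \ref{wsf}, $K$ is a weak set flow, and $\{0\}\times K_0\subset K\subset\F_0(K_0)$. Suppose $K$ is thin along $(t,x,e)$, and apply \ref{hole} with $Y=K$. Each $Z$ in the union defining $K$ is thin along $(t,x,e)$, so it satisfies the hypothesis of \ref{hole} for all small $s_1$. It therefore misses the open set
\begin{equation}\label{horn}
\{(t+s,y):0<s<s_0,\ |y-x-\sqrt s\,e|<\sqrt s/2\},
\end{equation}
which does not depend on $Z$. Hence $K$ misses it too. For the last statement, observe that $(K\cap\{t\le a\})\cup Z$ is a film-free weak set flow.
\end{proof}

\begin{lemma}\label{absorb}
Suppose $D\subset[a,\infty)\times\R^n$ is compact, $D(a)\subset K(a)$, and $K_{\ge a}\cup D$ is a weak set flow. Suppose also that, for some $c>0$, each slice $D(a+s)$ is a union of closed balls of radius $c\sqrt s$. Then $D\subset K$.

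In particular, $K$ contains every smooth flow of compact domains that starts inside a slice of $K$.
\end{lemma}

\begin{proof}
We may assume $c\le1/4$. Let $K_{\ge a}\cup D$ be thin along $(t,x,e)$. If $D(t+s)$ meets $\UU(x+\sqrt s\,e,\sqrt s/2)$, then it contains a ball of radius $c\sqrt s$ lying in $\B(x+\sqrt s\,e,\sqrt s)$. Thinness excludes this for small $s$. As $K$ is film-free, so is $K_{\ge a}\cup D$, and \ref{maximal} applies.
\end{proof}

\begin{para}[Cuts]\label{cuts}
Fix $a\ge0$. A \emph{system of cuts} is a finite family $\Gamma$ of pairs $(t_i,B_i)$, where $t_i>a$ and $B_i$ is an open ball of radius $r_i$ \emph{disjoint from $K(t_i)$}. Its \emph{cost} is
\[\textstyle|\Gamma|=\sum_i\bigl(r_i/\sqrt{t_i-a}\bigr)^k.\]
For compact $A\supset K(a)$, let $\F_a(A;\Gamma)$ be the weak set flow obtained by running the level set flow from $A$, and restarting it at each time $t_i$ from the current slice with $B_i$ removed. It contains $K_{\ge a}$, and it decreases when $\Gamma$ is enlarged. Cuts after the extinction time of $\F_a(A)$ have no effect, and we discard them.
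\end{para}

\begin{proposition}\label{approx}
For each $a\ge0$ there are systems of cuts $\Gamma_j$ with $|\Gamma_j|\to0$ and $\F_a(K(a);\Gamma_j)\to K_{\ge a}$.
\end{proposition}

\begin{proof}
Let $O$ be the set of points of $[a,\infty)\times\R^n$ having a neighbourhood which is missed by $\F_a(K(a);\Gamma)$ for systems $\Gamma$ of arbitrarily small cost. It is relatively open. The cost is subadditive under unions. We can therefore choose $\Gamma_j$ with $|\Gamma_j|\to0$, such that each compact subset of $O$ is eventually missed by $\F_a(K(a);\Gamma_j)$. Pass to a subsequence along which these sets converge to a weak set flow $Y$. Then $Y\cap O=\emptyset$, $Y(a)=K(a)$, and $Y\supset K_{\ge a}$. By \ref{maximal} it remains to show that $Y$ is film-free.

Let $Y$ be thin along $(t,x,e)$, and take $s_0$ and $\omega$ from \ref{hole}. Then $K$ is also thin along $(t,x,e)$, and $K$ is film-free. So for small $s_1$ the pair
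\[\bigl(t+s_1,\ \UU(x+\sqrt{s_1}\,e,\omega(s_1)\sqrt{s_1})\bigr)\]
is a permitted cut, of cost at most $\omega(s_1)^k$. Add it to $\Gamma_j$ to obtain $\Gamma_j'$. Any limit of the flows $\F_a(K(a);\Gamma_j')$, taken from their restart at time $t+s_1$ onwards, satisfies the hypotheses on $Z$ in \ref{hole}.

Consequently any given compact subset of \eqref{horn} is missed by $\F_a(K(a);\Gamma_j')$, if we take first $s_1$ small and then $j$ large. In doing so we can make $|\Gamma_j'|$ arbitrarily small. Thus \eqref{horn} lies in $O$, and is disjoint from $Y$.
\end{proof}

We now use this approximation to construct Brakke flows on $M$.

\begin{definition}
A finite Radon measure $\nu$ \emph{encloses} a compact set $A\subset\R^n$ if there are sets $E_j$ of finite perimeter such that
\begin{enumerate}
\item each $E_j$ contains a neighbourhood of $A$,
\item each neighbourhood of $A$ contains $E_j$ for all large $j$,
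\item $\limsup_j|D\mathbf 1_{E_j}|(\phi)\le\nu(\phi)$ for all non-negative $\phi\in C_c(\R^n)$.
\end{enumerate}
By mollification, the $E_j$ may be taken open with smooth boundary.
\end{definition}

\begin{para}\label{encl}
Suppose $\nu$ encloses $A$. Then $\nu\ge|D\mathbf 1_A|$ by lower semicontinuity, and the following hold.
\begin{enumerate}[label=\ref{encl}.\arabic*]
\item\label{e1} $\nu\weight\partial A$ encloses $A$, because any limit of the measures $|D\mathbf 1_{E_j}|$ is supported in $\partial A$.
\item\label{e2} If $Q$ is a compact convex body, then $\nu+\HH^k\weight\partial Q$ encloses both $A\cup Q$ and $A\setminus\Int Q$. One adds to $E_j$ a slightly larger copy of $Q$, or removes a slightly smaller one.
\item\label{e3} If $A$ is a smooth domain near $x\in\partial A$, and $B$ is a small open ball about $x$, then $\nu\weight(\R^n\setminus B)+\HH^k\weight(B\cap\partial A)$ encloses $A$. Inside $B$ one replaces $E_j$ by the $1/j$-neighbourhood of $A$. The perimeter created on $\partial B$ is discarded by \ref{e1}, since $\HH^k(\partial B\cap\partial A)=0$.
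\end{enumerate}
A diagonal argument also gives:
\begin{enumerate}[label=\ref{encl}.\arabic*,resume]
\item\label{e4} If $\nu_j$ encloses $A_j\supset A$, $\nu_j\to\nu'$, and each neighbourhood of $A$ eventually contains $A_j$, then $\nu'$ encloses $A$.
\end{enumerate}
\end{para}

\begin{lemma}\label{outer}
Suppose $\nu$ encloses $A$, and let $Z=\F_a(A)$. Then there is a Brakke flow on $[a,\infty)$ such that $\mu(a)\le\nu$, $\mu(t)$ encloses $Z(t)$ for every $t\ge a$, and $\spt\|V\|=\partial Z$ in $\{t>a\}$.
\end{lemma}

\begin{proof}
Take smooth sets $E_j$ as in the definition, and let $\mu_j(t)$ and $E_j(t)$ be given by \ref{enhanced}, starting at time $a$. Let $N_j$ be the weak set flow associated to $\mu_j$ in \ref{incl}. Off $N_j$, the function $(t,x)\mapsto\mathbf 1_{E_j(t)}(x)$ has a locally constant representative $\chi_j$.

By \ref{avoid}, the slices of $N_j$ and $Z$ stay a positive distance apart. The set $Z\cap\{\chi_j=0\}$ is relatively open and closed in $Z$, with empty initial slice. It is therefore empty, and $\chi_j=1$ near $Z$. The closed set $N_j\cup\{\chi_j=1\}$ has its boundary in $N_j$, so it is a weak set flow by \ref{test}. Hence it lies in $\F_a(\overline{E_j})$, and these sets converge to $Z$ by \ref{wsf}.

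Let $\mu$ be a subsequential limit of the $\mu_j$, as in \ref{compact}. The sets $\{\chi_j(t,\cdot)=1\}$ show that $\mu(t)$ encloses $Z(t)$. In $\{t>a\}$, $\spt\|V\|$ is the limit of the sets $N_j\subset\F_a(\overline{E_j})\setminus Z$, so it lies in $\partial Z$. Conversely, in any ball about a point of $\partial Z$, the function $\chi_j$ takes both values for large $j$. That ball then meets $N_j$.
\end{proof}

\begin{definition}
A Brakke flow on $[a,\infty)$ is a \emph{boundary flow} if $\spt\|V\|\subset M$ and $\mu(t)$ encloses $K(t)$ for every $t\ge a$.
\end{definition}

\begin{lemma}\label{full}
Every boundary flow has $\spt\|V\|=M$ in $\{t>a\}$.
\end{lemma}

\begin{proof}
Suppose $\|V\|$ vanishes near $X=(t,x)$, where $t>a$. Choose $r>0$ and $a<b<t$ with $\mu(b)(\UU(x,r))=0$ and $2k(t-b)<r^2$. Then $X$ lies in the connected open set
\[\Omega=\{(b+s,y):s>0,\ |y-x|^2+2ks<r^2\}.\]
Apply \ref{outer} to $K(b)$ and $\mu(b)$. The resulting flow vanishes on $\Omega$ by \ref{mono}. Thus $\F_b(K(b))$ either misses $\Omega$ or contains it. In the first case $X\notin K$. In the second case $\B(x,r)\subset K(b)$, and so $\Omega\subset K$ by \ref{absorb}. In both cases $X\notin M$.
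\end{proof}

\begin{proposition}\label{exist}
Suppose $\nu_j$ encloses $A_j\supset K(a)$, where the sets $A_j$ and the masses of $\nu_j$ are uniformly bounded. Suppose $|\Gamma_j|\to0$ and $\F_a(A_j;\Gamma_j)\to K_{\ge a}$. Define $\mu_j$ by applying \ref{outer} between consecutive cut times, starting from $\nu_j$, and adding $\HH^k\weight\partial B_i$ at each cut, as \ref{e2} permits. Then a subsequence of $\mu_j$ converges at every time to a boundary flow.

In particular, if $\nu$ encloses $K(a)$, there is a boundary flow on $[a,\infty)$ with $\mu(a)\le\nu$.
\end{proposition}

\begin{proof}
The cut times are bounded, so the total added mass is at most $C|\Gamma_j|$. By \ref{compact} a subsequence converges to a Brakke flow $\mu$, and $\mu(t)$ encloses $K(t)$ by \ref{e4}. The space-time measure of $\mu_j$ is carried by $\partial\F_a(A_j;\Gamma_j)$. This set misses $\Int K$, and eventually lies in any given neighbourhood of $K$. Hence $\spt\|V\|\subset M$. For the last statement take $A_j=K(a)$ and use \ref{approx}.
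\end{proof}

\section{Tangent Flows and Partial Regularity}\label{sec:reg}

In this section $K_0$ is any compact set enclosed by some measure $\nu_0$. For a smooth domain we take $\nu_0=\HH^k\weight\partial K_0$. By \ref{exist} we may fix a boundary flow $\mu$ on $[0,\infty)$ with $\mu(0)\le\nu_0$.

A point of $M\cap\{t>0\}$ is \emph{regular} if, in a neighbourhood and after a spatial rotation, $K$ is the subgraph of a smooth solution of graphical mean curvature flow. The other points of $M\cap\{t>0\}$ form the relatively closed set $\Sigma$.

We begin with the barrier which opens up a crossing. It is a compact domain whose mean curvature vector points outwards throughout finitely many given wedges.

\begin{lemma}\label{barrier}
Write $\R^n=L\times\R^2$. Let $W_1,\dots,W_l\subset\R^2$ be closed sectors with vertex $0$ and opening angles in $[0,\pi)$, any two of which meet only at $0$. Then there is a smooth $f\colon\R^n\to\R$ such that $D_1=\{f\le1\}$ is compact, $f(0)<1$, $\nabla f\ne0$ on $\{f=1\}$, and
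\[\textstyle\trace\bigl(D^2f|(\nabla f)^\perp\bigr)<-1\quad\text{on }\{f=1\}\cap\bigl(L\times\bigcup_iW_i\bigr).\]
\end{lemma}

\begin{proof}
Write $x=(z,w)$, and let $a_i$ be the unit bisector of $W_i$. Choose a function $\xi$ on $\R^2$ which is positively $1$-homogeneous, smooth away from $0$, equal to $w\cdot a_i$ near $W_i\setminus\{0\}$, and satisfies $c_0|w|\le\xi(w)\le|w|$ for some $0<c_0\le1$.

Put $\delta=c_0^3/20$. For small $\eps>0$, let $\beta$ be a smooth function on $[0,\infty)$ which vanishes on $[0,\eps]$ and satisfies $0\le\beta''(s)\le\delta/s$, with $\beta''(s)=\delta/s$ for $s\ge2\eps$. Define
\[f(z,w)=|z|^2+\beta(\xi(w))-\langle w\rangle,\qquad\langle w\rangle=(|w|^2+\eps^2)^{1/2}.\]
This is smooth, and $f(0)=-\eps$. Convexity of $\beta$ gives $x\cdot\nabla f\ge f$, so $\nabla f\ne0$ on $\{f=1\}$. For $s\ge4\eps$ we have $\beta(s)\ge\frac12\delta s\log(s/4\eps)$. Hence $D_1$ is compact, and $\sup_{D_1}\langle w\rangle\to0$ as $\eps\to0$.

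Consider a point of $\{f=1\}$ with $w\in W_i$. Let $\tau\in\R^2$ be a unit vector perpendicular to $w$. We claim that the projection of $\tau$ to $(\nabla f)^\perp$ has squared length at least $c_0^2/5$. If $w=0$ then $\nabla f=2z$, and this is clear. Otherwise put $p=\beta'(\xi(w))$. Then $|\nabla f\cdot\tau|\le p$ and $\nabla f\cdot w/|w|\ge c_0p-1$, so
\[q:=|\nabla f|^2-(\nabla f\cdot\tau)^2\ge4|z|^2+(c_0p-1)_+^2.\]
If $p\ge2/c_0$, then $q\ge c_0^2p^2/4$. If $p<2/c_0$, then $\beta(\xi)\le p\xi\le1/2$ for small $\eps$. In that case $|z|^2\ge1/2$, and again $q\ge2\ge c_0^2p^2/4$. Therefore $q/|\nabla f|^2\ge c_0^2/5$, as claimed.

At this point
\[D^2f\le2L+\beta''(\xi)\,a_i\otimes a_i-\langle w\rangle^{-1}\tau\otimes\tau,\qquad\beta''(\xi)\le\frac{2\delta}{c_0\langle w\rangle},\]
where the second bound uses that $\beta''(\xi)=0$ if $|w|\le\eps$. The trace in question is thus at most $2k-c_0^2/(10\langle w\rangle)$. This is less than $-1$ for small $\eps$.
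\end{proof}

\begin{lemma}\label{twosided}
Suppose $X\in M\cap\{t>0\}$, and the tangent flow of $\mu$ at $X$ is unique and is a static book. Then the book is supported on a hyperplane. Moreover, in suitable coordinates and for small $r$, $K^{X;r}$ contains any given compact subset of $\R\times\{x_n<0\}$, and misses any given compact subset of $\R\times\{x_n>0\}$.
\end{lemma}

\begin{proof}
Translate $X$ to $(0,0)$. Let $N=\bigcup_i(L+[0,\infty)e_i)$ be the support of the book. By \ref{full} and \ref{compact}, $M^{X;r}\to\R\times N$ as $r\downarrow0$.

Let $\Omega$ be a component of $\R^n\setminus N$, and $y\in\Omega$. The curve $r\mapsto(0,ry)$ avoids $M$ for small $r$, so it stays either inside or outside $K$. Call $\Omega$ \emph{full} or \emph{empty} accordingly. By connectedness, each compact subset of $\R\times\Omega$ is, for small $r$, contained in $K^{X;r}$ if $\Omega$ is full, and disjoint from $K^{X;r}$ if $\Omega$ is empty.

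\emph{No half-plane separates two empty components.} Suppose $L+[0,\infty)e_i$ does, and let $e$ be a large positive multiple of $e_i$. Then $K$ is thin along $(0,0,e)$. As $K$ is film-free, $K^{X;r}$ misses a fixed neighbourhood of $(1,e)$ for small $r$. This contradicts $M^{X;r}\to\R\times N$.

\emph{Some empty component has angle at least $\pi$.} Suppose not. By the previous step, the complement of the full components has the form $L\times\bigcup_iW_i$, with $W_i$ as in \ref{barrier}. Here a half-plane between two full components gives a sector of angle $0$. Take $f$ and $D_1$ from \ref{barrier}, and let $P$ be the part of $\partial D_1$ on which $\trace(D^2f|(\nabla f)^\perp)\ge-1$. It is a compact subset of the union of the full components. Put
\[g(t,x)=f\bigl(x/(c\sqrt t)\bigr),\qquad D=\{(t,x):0\le t\le t_*,\ x\in c\sqrt t\,D_1\}.\]
For $x\in c\sqrt t\,(\partial D_1\setminus P)$ we have
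\[\textstyle t\,\mathbf Ng(t,x)\ge c^{-2}-\frac12\sup_{y\in\partial D_1}y\cdot\nabla f(y)>0\]
once $c$ is small. Then choose $t_*$ so small that $c\sqrt t\,P\subset K(t)$ for $0<t\le t_*$.

We verify \ref{test} for $K_{\ge0}\cup D$. At points of $K$ it holds because $K$ is a weak set flow. At a point $(t,x)$ of $D\setminus K$, a test function $\psi$ with $\nabla\psi\ne0$ can have a minimum only if $x\in c\sqrt t\,(\partial D_1\setminus P)$. There $\nabla\psi=-\lambda\nabla g$ for some $\lambda>0$. The function $\psi+\lambda g$ has vanishing spatial gradient at $(t,x)$, and its restriction to $\{g=1\}$ has a minimum there relative to the past. So its time derivative is non-positive, and its Hessian on $(\nabla g)^\perp$ is non-negative. This gives $\mathbf N\psi\le-\lambda\mathbf Ng<0$.

Now \ref{absorb} yields $D\subset K$. Then $K^{X;r}$ contains a fixed neighbourhood of $(1,0)$ for small $r$. This again contradicts $M^{X;r}\to\R\times N$.

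Since $\sum_i\theta_ie_i=0$, a component of angle at least $\pi$ occurs only if $N$ is a hyperplane. One of its sides is empty, and by the first step the other is full.
\end{proof}

The plane in \ref{twosided} may have multiplicity greater than one, so \ref{brakke} does not apply to $\mu$. We will apply it to a different boundary flow, which starts at the time of $X$.

\begin{lemma}\label{forward}
Let $X=(t_0,x_0)$ be as in \ref{twosided}. Then there is $s_0>0$ such that $\Sigma$ contains no point $(t_0+s,x)$ with $0<s<s_0$ and $|x-x_0|^2\le s$.
\end{lemma}

\begin{proof}
Translate $X$ to $(0,0)$ and use the coordinates of \ref{twosided}. As $t_0>0$, the measure now called $\mu(0)$ satisfies $\mu(0)(\B(x,R))\le\Lambda R^k$ for all $x$ and $R$, by \ref{mono}.

\emph{Step 1: adding a cap.} Choose $\eps(r)>0$ with $\eps(0+)=0$ and $K(0)\cap\B(0,r)\subset\{x_n<\eps(r)r\}$. Put
\begin{gather*}
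Q_r=\B(0,r)\cap\{x_n\le\eps(r)r\},\qquad A_r=K(0)\cup Q_r,\\
\nu_r=\bigl(\mu(0)\weight\partial(K(0))+\HH^k\weight\partial Q_r\bigr)\weight\partial A_r.
\end{gather*}
By \ref{e1} and \ref{e2}, $\nu_r$ encloses $A_r$. Its density ratios are bounded independently of $r$. Moreover:
\begin{enumerate}[label=(\alph*)]
\item In $\UU(0,r)$, $\nu_r$ equals $\HH^k\weight\{x_n=\eps(r)r\}$.
\item For each $\eta>0$, if $r\le R$ and $R$ is small, then $\spt\nu_r\cap\B(0,R)\subset\{|x_n|\le\eta R\}$.
\end{enumerate}
The second statement follows from \ref{twosided}, which shows that the lower part of $\partial Q_r$ lies in the interior of $K(0)$.

Take $\Gamma_j$ from \ref{approx}, for the starting time $0$. For fixed $j$, \ref{wsf} applied between the cut times gives $\F_0(A_r;\Gamma_j)\to\F_0(K(0);\Gamma_j)$ as $r\downarrow0$. We can thus choose $r_j\downarrow0$ with $\F_0(A_{r_j};\Gamma_j)\to K_{\ge0}$. Let $\mu_j$ be the flows of \ref{exist} starting from $\nu_{r_j}$. We may assume that they converge to a boundary flow $\mu'$.

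By the definition of the cost, the mass added to $\mu_j$ up to any time $T$ is at most $C|\Gamma_j|T^{k/2}$. The monotonicity formula centred at $(2T,x)$ then gives
\begin{equation}\label{massbound}
\mu_j(t)(\B(x,\sqrt T))\le CT^{k/2}\qquad\text{for }0\le t\le T,
\end{equation}
with $C$ independent of $j$, $x$ and $T$. Both bounds are scale invariant. Hence \ref{compact} applies to arbitrary parabolic rescalings of the $\mu_j$ about the origin.

\emph{Step 2: a single sheet persists.} Fix a radially non-increasing $\phi\in C_c^\infty(\R^n)$ with integral $1$ over $\{x_n=0\}$. Its integral over any hyperplane is at most $1$. Put
\[\textstyle m_j(t)=t^{-k/2}\int\phi(x/\sqrt t)\,d\mu_j(t).\]
We claim that there is $t_*>0$ such that $m_j\le3/2$ on $(0,t_*]$ for all large $j$.

For fixed $j$ we have $m_j(t)=0$ for small $t$, by \ref{mono}, since $0\notin\spt\nu_{r_j}$. So if the claim fails, then along a subsequence there are $t_j\downarrow0$ with
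\[m_j(t_j)>3/2,\qquad m_j\le3/2\ \text{ on }(0,t_j/2).\]
Rescale $\mu_j$ by $\sqrt{t_j}$ and pass to a limit $\mu_\infty$, which is a Brakke flow on $[0,\infty)$. It satisfies $\mu_\infty(1)(\phi)\ge3/2$.

We may assume that $r_j/\sqrt{t_j}$ either tends to infinity or is bounded. By (a) in the first case and (b) in the second, $\mu_\infty(0)$ is carried by a hyperplane $\Pi$. In the first case $\mu_\infty(0)\le\HH^k\weight\Pi$, and in the second $\Pi=\{x_n=0\}$. Applying \ref{mono} to large balls shows that every $\mu_\infty(t)$ is carried by $\Pi$. By \ref{constancy}, $\mu_\infty(t)=\theta(t)\HH^k\weight\Pi$ for almost all $t$, with $\theta$ integer valued and non-increasing.

In the first case $\theta\le1$ because of the initial measure. In the second, $\theta\le3/2$ on $(0,1/2)$, so again $\theta\le1$. Brakke's inequality now gives $\mu_\infty(1)(\phi)\le1$, a contradiction. This proves the claim.

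\emph{Step 3: regularity.} The claim and \eqref{massbound} pass to $\mu'$. Consider any limit of parabolic blow-ups of $\mu'$ at the origin. By \ref{full}, its support in $\{t>0\}$ is the limit of the sets $M^{X;r}$, which is $\{x_n=0\}$. By \ref{constancy} and the claim, its multiplicity is one. Hence \ref{brakke} shows that, for all small $r$, $M^{X;r}$ is a smooth graph near $\{1\}\times\B(0,2)$. By \ref{twosided}, $K^{X;r}$ is its subgraph there. Taking $r=\sqrt s$ finishes the proof.
\end{proof}

\begin{theorem}\label{dimension}
$\dim_\rho\Sigma\le k$.
\end{theorem}

\begin{proof}
By \textbf{Theorem \ref{C}} and \ref{full}, it suffices to treat the set $\Sigma'$ of points of $\Sigma$ which satisfy the hypothesis of \ref{twosided}. Fix a countable dense set of unit vectors. By \ref{twosided} and \ref{forward}, for each $X\in\Sigma'$ there are a vector $v$ in this set and a positive integer $j$ such that
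\[|(x'-x)\cdot v|\le\tfrac12\rho(X,X'),\qquad t'-t\le|x'-x|^2\]
for all $X'\in\Sigma$ with $\rho(X,X')\le1/j$.

Divide $\Sigma'$ into countably many pieces, on each of which $v$ and $j$ are constant and the diameter is at most $1/j$. For two points of one piece we may exchange their roles. This gives $|t'-t|\le|x'-x|^2$, and so
\[\rho(X,X')=|x'-x|\le2\,\bigl|(x'-x)-((x'-x)\cdot v)v\bigr|.\]
Each piece is therefore the image of a subset of $v^\perp\cong\R^k$ under a Lipschitz map into $(\R\times\R^n,\rho)$.
\end{proof}

The flow $\mu$ might carry higher multiplicity on $M\setminus\Sigma$. This can be removed without changing $M$.

\begin{proposition}\label{unit}
There is a boundary flow $\bar\mu$ on $[0,\infty)$ with $\bar\mu(0)\le\nu_0$ and $\bar\mu(t)=\HH^k\weight M(t)$ for almost all $t$.
\end{proposition}

\begin{proof}
Let $(t_i,x_i)$ be a dense sequence of regular points. Given $m$, we modify $\mu$ at the times $t_1,\dots,t_m$, taken in increasing order. At time $t_i$ we use \ref{e3} to replace the current measure by $\HH^k\weight M(t_i)$ in a small ball about $x_i$. This does not increase the measure. We then continue with a boundary flow from \ref{exist}. The result is a boundary flow $\mu^m$. By \ref{compact} and \ref{e4}, a subsequence converges to a boundary flow $\bar\mu$.

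Let $(t,x)$ be a regular point. Choose a cylinder about it in which $M$ is a smooth graph over a ball, and a point $(t_i,x_i)$ of the cylinder with $t_i<t$. For $m\ge i$, \ref{constancy} shows that $\mu^m$ has multiplicity at most one in this cylinder after time $t_i$. The same holds for $\bar\mu$, and by \ref{full} its multiplicity there is exactly one.

By \ref{dimension}, $\HH^k(\Sigma(t))=0$ for almost all $t$. Since $\bar\mu(t)$ is rectifiable for almost all $t$, the conclusion follows.
\end{proof}

\begin{proof}[Proof of \textbf{Theorem \ref{A}}]
Let $K$ be as in \ref{K}. Before the first singular time, $\F_0(K_0)$ is the classical evolution of $K_0$, see \cite{ES}. By \ref{absorb}, $K$ agrees with it there. In particular $M(0)=\partial K_0$, and $\Sigma$ is closed.

Statement \ref{A1} follows from \ref{unit} and \ref{full}. Here $\bar\mu(0)=\HH^k\weight\partial K_0$, because $|D\mathbf 1_{K_0}|\le\bar\mu(0)\le\nu_0$. By \ref{incl} we then have $M\subset\F_0(\partial K_0)$. The remaining assertions of \ref{A3} are immediate from \ref{thin} and \ref{K}.

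The dimension bound in \ref{A2} is \ref{dimension}. A set of parabolic diameter $d$ meets the time slices in a set of times of measure at most $d^2$. Hence, if $\sigma\ge2$ and $\Sigma$ is null for the $\sigma$-dimensional parabolic Hausdorff measure, then $\HH^{\sigma-2}(\Sigma(t))=0$ for almost all $t$. We let $\sigma\downarrow k$ if $k\ge2$, and take $\sigma=2$ if $k=1$.
\end{proof}

\begin{proof}[Proof of \textbf{Theorem \ref{B}}]
We have $K\subset\{u\le0\}$ and $M\subset\{u=0\}$. For $c>0$, the set $\{u\le-c\}$ is a weak set flow which is disjoint from $M$ and starts inside $K_0$. Its part outside $K$ is relatively open and closed, with empty initial slice, and is therefore empty. Thus $\{u<0\}\subset K$.

By \ref{A1} and \ref{A2} the regular points are dense in $M$, so $K$ is the closure of its interior. The part of $\Int K$ outside the closure of $\{u<0\}$ is an open subset of $\{u=0\}$, and so is empty by hypothesis. Hence $K$ is the closure of $\{u<0\}$.
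\end{proof}

\end{document}
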